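\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\trn}{\mathrm{tr}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{On a necessary and sufficient condition for superconcentration of Gaussian fields}
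\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which Gaussian fields have a superconcentrated supremum. Let $\X$ and $\X'$ be independent copies of a centered field with covariance $R$ and maximal variance $\sigma^2$, let $I$ and $I'$ be their maximizers, and put $\kappa=\E[R(I,I')+X_{I'}X'_{I}]$. We prove that the variance of the supremum lies between $\kappa/2$ and $C\sigma^2/\log(\e\sigma^2/\kappa)$. Both bounds are optimal up to constants. Thus superconcentration, or equivalently disorder chaos, holds exactly when $\kappa=o(\sigma^2)$. We also obtain a polynomial rate of chaos, an exponential deviation bound at the improved scale, and polynomially many near-orthogonal peaks.

These results come from an inequality for arbitrary convex functions of a Gaussian vector, which controls all low-degree Hermite coefficients by those of degrees one and two. It also gives an analogue of the Benjamini--Kalai--Schramm theorem for convex sets: they are noise sensitive if and only if their correlations with polynomials of degree at most two tend to zero.
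\end{abstract}

\section{Introduction}

Let $\X=\{X_i:1\leq i\leq N\}$ be a centered Gaussian field. We write $R(i,j)=\cov(X_i,X_j)$, $\sigma^2=\max_i\var X_i>0$, $M=\max_i X_i$ and $m=\E M$. The concentration inequality of Sudakov--Tsirelson \cite{ST} and Borell \cite{Borell} gives
\begin{equation}\label{eq-borell}
\P(|M-m|\geq r\sigma)\leq 2\e^{-r^2/2}\quad\mbox{for all } r\geq0,
\end{equation}
and the Poincar\'e inequality gives $\var M\leq\sigma^2$. A sequence of fields is \emph{superconcentrated} if $\var M=o(\sigma^2)$. Ding, Eldan and Zhai \cite{DEZ} raised two questions about this situation:
\begin{enumerate}[(a)]
\item What does the failure of sharpness in \eqref{eq-borell} say about the field?
\item Which explicit conditions on the field force such a failure?
\end{enumerate}

Much is known about the first question. Chatterjee \cite{Cha08,Cha14} showed that superconcentration is equivalent to \emph{chaos}, the instability of the maximizer under a small perturbation of the field, and that for non-negative correlations it implies \emph{multiple peaks}. The sign condition was removed in \cite{DEZ}, where the number of peaks was also greatly increased. Valettas \cite{Val} showed that the variance decides whether \eqref{eq-borell} can be reversed up to constants.

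For the second question, the main general tool is Talagrand's $L^1$--$L^2$ inequality \cite{Tal,CEL}. It requires a basis in which the partial derivatives are rarely large, and it gives only a sufficient condition. It gives no gain, for instance, for a spin glass written in the basis of its couplings. A condition of another kind, a large expected supremum, was shown in \cite{DEZ} to improve the exponent in \eqref{eq-borell}, and the optimal exponent was recently found by Chen \cite{Chen}. That condition does not imply superconcentration. For particular models very precise results are now available, notably for the Sherrington--Kirkpatrick model \cite{AL,OpenAI}, but they rest on the structure of the model.

In this paper we give a condition which is both necessary and sufficient, for every Gaussian field. Discarding repetitions, we may assume that the maximizer $I$ of $\X$ is almost surely unique. Let $\X'$ be an independent copy of $\X$, with maximizer $I'$, and define
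\begin{equation}\label{eq-kappa-field}
\kappa=\E\big[R(I,I')+X_{I'}X'_{I}\big].
\end{equation}
We will see that $0<\kappa\leq\sigma^2$. For $0\leq\rho\leq1$, let $I^\rho$ be the maximizer of $\rho\X+\sqrt{1-\rho^2}\,\X'$. Throughout, $C$ and $c$ are positive absolute constants whose values may change from line to line.

\begin{theorem}\label{thm-field}
For every centered Gaussian field, all $0\leq\rho\leq1$ and all $r\geq0$,
\begin{gather}
\frac\kappa2\leq\var M\leq\frac{C\sigma^2}{\log(\e\sigma^2/\kappa)},\label{eq-field-var}\\
\rho\kappa\leq\E R(I,I^\rho)\leq C\sigma^2\Big(\frac\kappa{\sigma^2}\Big)^{c(1-\rho)},\label{eq-field-chaos}\\
\P(|M-m|\geq r\sigma)\leq C\exp\Big(-cr\sqrt{\log(\e\sigma^2/\kappa)}\Big).\label{eq-field-tail}
\end{gather}
In particular, a sequence of fields is superconcentrated if and only if $\kappa=o(\sigma^2)$.
\end{theorem}

Chaos concerns two almost identical copies of the field. The theorem says that it can be read off from two \emph{independent} copies. Neither bound in \eqref{eq-field-var} can be improved beyond constants. For $N=1$ we have $\kappa=\var M=\sigma^2$. For $N\geq2$ independent standard variables, symmetry gives $\kappa=1/N+m^2/(N-1)$, while $\var M$ is of order $1/\log N$.

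The only property of the supremum that we use is convexity. Let $g$ be a standard Gaussian vector in $\R^n$, with law $\gamma$. Let $g^\rho=\rho g+\sqrt{1-\rho^2}\,g'$, where $g'$ is an independent copy of $g$. We write $|\cdot|$ for the Euclidean norm of a vector and for the Hilbert--Schmidt norm of a matrix. For $f\in L^2(\gamma)$, set
\[
b(f)=\E[gf(g)],\qquad A(f)=\E[(gg^T-\Id)f(g)],\qquad \kappa(f)=|b(f)|^2+|A(f)|^2 .
\]
Thus $b(f)$ and $A(f)$ are the Hermite coefficients of degrees one and two. For smooth $f$ of moderate growth, they are the mean gradient and the mean Hessian.

\begin{theorem}\label{thm-convex}
Let $f:\R^n\to\R$ be a non-constant convex function with $\cE=\E|\nabla f(g)|^2<\infty$, and write $\kappa=\kappa(f)$. Then $0<\kappa\leq\cE$, and for all $0\leq\rho\leq1$,
\begin{equation}\label{eq-main}
\rho\kappa\leq\E\langle\nabla f(g),\nabla f(g^\rho)\rangle\leq C\cE\Big(\frac\kappa\cE\Big)^{c(1-\rho)},
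\qquad
\frac\kappa2\leq\var f(g)\leq\frac{C\cE}{\log(\e\cE/\kappa)} .
\end{equation}
If $f$ is also $\sigma$-Lipschitz, then $f(g)$ satisfies the deviation bound \eqref{eq-field-tail}.
\end{theorem}

Convexity cannot be dropped: the function $\sin x_1\sin x_2\sin x_3$ has $\kappa=0$. Both terms of $\kappa$ are needed, as a linear function and the Euclidean norm show. The theorem applies equally to non-centered fields, and to the free energy $\beta^{-1}\log\sum_i\e^{\beta X_i}$ uniformly in $\beta>0$.

We now describe some consequences. The first concerns multiple peaks. By \cite[Theorem 2.1]{DEZ}, for any $\epsilon,\delta,\zeta\in(0,1]$, with probability at least $1-C\var M/(\delta m)^2-\zeta$ there are $\lfloor\exp(c\epsilon^2\delta\zeta\sigma^2/\var M)\rfloor$ indices $i$ with $X_i\geq(1-\delta)m$ whose pairwise covariances are at most $\epsilon\sigma^2$ in absolute value. Inserting \eqref{eq-field-var} gives the following.

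\begin{cor}
For any $\epsilon,\delta,\zeta\in(0,1]$, with probability at least $1-C\sigma^2/(\delta m)^2-\zeta$, the number of such near-orthogonal peaks is at least $\lfloor(\sigma^2/\kappa)^{c\epsilon^2\delta\zeta}\rfloor$.
\end{cor}

Symmetry alone often determines $\kappa$, or bounds it.

\begin{cor}\label{cor-sym}
Let $M=\sup_{v\in T}\langle v,g\rangle$ for a compact set $T\subset\R^n$, $T\neq\{0\}$, and put $m=\E M$ and $\sigma=\max_{v\in T}|v|$.
\begin{enumerate}[(i)]
\item Suppose that $T$ is preserved by a group of orthogonal maps whose non-zero invariant subspaces all have dimension at least $d\geq2$. Then $\kappa\leq m^2/d$, and hence
\[
\var M\leq\frac{C\sigma^2}{\log(2+d\sigma^2/m^2)} .
\]
\item Suppose that $M$ is a norm of $g$ whose mean cannot be decreased by a volume-preserving linear map, and let $k=m^2/\sigma^2$ be its Dvoretzky dimension. Then $\kappa=\sigma^2k/n$. Hence such norms are superconcentrated if and only if $k=o(n)$.
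\end{enumerate}
\end{cor}

For example, let $p\geq2$ and maximize $\sum g_{i_1\dots i_p}x^1_{i_1}\cdots x^p_{i_p}$ over $x^1\in\Sigma_1,\dots,x^p\in\Sigma_p$, where the $\Sigma_j\subset\R^n$ are arbitrary compact sets invariant under signed permutations of the coordinates. Part (i) applies with $d=n^p$, and a net argument gives $m^2\leq C_pn\sigma^2$. Hence $\var M\leq C_p\sigma^2/\log n$, with no information needed on the limiting energy. In the setting of (ii), the bound \eqref{eq-field-tail} was proved for $1$-unconditional norms by Paouris and Valettas \cite{PV}, following Tikhomirov \cite{Tik}.

Our last result is about sets. Benjamini, Kalai and Schramm \cite{BKS} proved that monotone Boolean functions are noise sensitive exactly when their Fourier weight of degree one tends to zero. Keller and Kindler \cite{KK} made this quantitative. De, Nadimpalli and Servedio \cite{DNS} developed an analogy between monotone functions and symmetric convex sets, with the Hermite coefficients of degree two in the role of influences. The following is the Benjamini--Kalai--Schramm theorem in that setting, and it needs no symmetry.

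\begin{theorem}\label{thm-sets}
Let $K\subseteq\R^n$ be convex and let $\kappa=\kappa(\1_K)$. For all $0\leq\rho<1$,
\[
\tfrac12\rho^2\kappa\leq\P(g\in K,\ g^\rho\in K)-\gamma(K)^2\leq C\kappa^{c(1-\rho)} .
\]
\end{theorem}

Let us indicate where the difficulty lies. The Hessian of a convex function is positive semidefinite, so one would like to treat it as a non-negative function with small mean and apply hypercontractivity. This fails for matrices. The function $xx^T/n$ has mean $\Id/n$, which is small in Hilbert--Schmidt norm, yet it is stable under noise. It hides in a direction that moves with $x$. Our main new ingredient is that a \emph{Hessian} cannot hide entirely in this way, because its Hermite coefficients are fully symmetric tensors. This step uses compactness, so our constants, though absolute, are not explicit.

The paper is organized as follows. Section \ref{sec-hessian} proves the statement about Hessians. Section \ref{sec-super} combines it with an entropy estimate to prove \eqref{eq-main}. Section \ref{sec-dev} proves the deviation bound, Theorem \ref{thm-field} and Corollary \ref{cor-sym}. Section \ref{sec-sets} proves Theorem \ref{thm-sets}.

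\section{A Hessian cannot hide in a rare subspace}\label{sec-hessian}

We first fix notation. The Euclidean norm of any tensor is $|\cdot|$, with inner product $\langle\cdot,\cdot\rangle$. The operator and trace norms of a matrix are $|\cdot|_\op$ and $|\cdot|_\trn$, and $\preceq$ is the positive semidefinite order. For a function $F$ on $\R^n$ we write $\E F=\E F(g)$ and $\|F\|^2=\E|F|^2$. The projection onto Hermite degree $j$ is $\Pi_j$, and
\[
P_\rho F(x)=\E F\big(\rho x+\sqrt{1-\rho^2}\,g\big)=\sum_{j\geq0}\rho^j\Pi_jF(x).
\]
By a \emph{Hessian} we mean $H=\nabla^2u$ for some $u$ in the Sobolev space $W^{2,2}(\gamma)$. Then $\Pi_jH=\nabla^2\Pi_{j+2}u$, and $P_\rho H$ is again a Hessian. Define
\[
Q(H)=\sum_{j\geq0}\frac{\|\Pi_jH\|^2}{(j+1)(j+2)},
\]
which equals $\var u-|\E\nabla u|^2$. The goal of this section is the following result, in which convexity plays no role.

\begin{theorem}\label{thm-hessian}
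For every $\eta>0$ there is $\delta>0$, independent of $n$, with the following property. Let $H$ be a Hessian with $\|H\|=1$, and let $\tau=\E H^2$. If $Z:\R^n\to\R^{n\times n}$ satisfies $\|Z\|\leq1$ and $\E|\tau^{1/2}Z|_\trn\leq\delta$, then
\[
\|H-Z\|^2\geq Q(H)-\eta .
\]
\end{theorem}

By Lemma \ref{lem-nu} below, the hypothesis on $Z$ says that its columns essentially lie in a random subspace of small average $\tau$-measure. It will be important that the loss in $Q$ is only polynomial in the degree.

A Hermite component of $H$ is obtained from a symmetric tensor by contracting all but two of its legs with Gaussian vectors. Call a leg thin if it is confined to a rare random subspace. At the start no leg is thin. We will show that contracting one leg can make at most one other leg thin. If we always contract that leg next, one of the last two legs is not thin. The model for this argument is the existence of pendent pairs for symmetric submodular functions \cite{Que}, applied to the entropies of the sets of legs. The ``at most one'' step, Lemma \ref{lem-mono}, is a relative of the weak monotonicity of quantum entropy \cite{LR} and of its operator form \cite{LKH}. None of these results is used in the proof.

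\subsection{Thin legs}

Let $\tau$ be a positive semidefinite $n\times n$ matrix of trace one. For a matrix $Z$ with $n$ rows, define the seminorm $\nu(Z)=|\tau^{1/2}Z|_\trn$.

\begin{lemma}\label{lem-nu}
\begin{enumerate}[(i)]
\item If $|B|_\op\leq1$ then $\nu(ZB)\leq\nu(Z)$. If $0\preceq U\preceq\Id$ then $\nu(UZ)\leq(\tr\tau U)^{1/2}|Z|$. In particular $\nu(Z)\leq|Z|$.
\item The projection $U$ onto the positive eigenspace of $ZZ^T-\tau$ satisfies $\tr\tau U+|(\Id-U)Z|^2\leq\nu(Z)$.
\item If $Z=[Z_1\cdots Z_r]$ is split into blocks of equal size and $y$ is standard Gaussian in $\R^r$, then $\E\nu(\sum_iy_iZ_i)\leq\nu(Z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is H\"older's inequality for Schatten norms, together with $U^2\preceq U$. For (ii), put $\omega=ZZ^T$. The left side equals $\frac12(\tr\omega+\tr\tau-|\omega-\tau|_\trn)$. By the Powers--St{\o}rmer inequality $|\omega^{1/2}-\tau^{1/2}|^2\leq|\omega-\tau|_\trn$ (see \cite{PS}), this is at most $\tr\tau^{1/2}\omega^{1/2}\leq|\tau^{1/2}\omega^{1/2}|_\trn=\nu(Z)$. For (iii), note that $\nu(Z)=\tr(\tau^{1/2}ZZ^T\tau^{1/2})^{1/2}$ is a concave function of $ZZ^T$, and apply Jensen's inequality.
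\end{proof}

Theorem \ref{thm-hessian} will be proved by contradiction. For the rest of this section, therefore, the dimension $n$, the matrix $\tau$ and all tensors and functions stand for \emph{sequences}, whose index is suppressed. We fix a non-principal ultrafilter and write $\lim$ for the limit along it. Sequences of tensors are bounded in norm, and sequences of functions are bounded in $L^2$. We write $F\approx F'$ if $\lim\E|F-F'|^2=0$.

\begin{lemma}\label{lem-hermite}
Let $F$ be a matrix-valued function of finitely many independent standard Gaussian vectors, with $\lim\E\nu(F)=0$. Then $\lim\E\nu(\Pi_jF)=0$ for each fixed $j$, where $\Pi_j$ acts in any one of these vectors.
\end{lemma}
\begin{proof}
Jensen's inequality gives $\E\nu(P_{1/2}F)\leq\E\nu(F)$. So the conclusion holds with any fixed polynomial in $P_{1/2}$ in place of $\Pi_j$. The spectrum of $P_{1/2}$ lies in $\{0\}\cup\{2^{-i}:i\geq0\}$, where $2^{-j}$ is an isolated point. By the Weierstrass theorem, $\Pi_j$ is a limit of such polynomials in operator norm on $L^2$, uniformly in the dimension. Since $\E\nu(\cdot)$ is dominated by the $L^2$ norm, the lemma follows.
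\end{proof}

Fix $k\geq2$, the same for all terms of the sequence. Let $\cH$ be the ultraproduct of the spaces $(\R^n)^{\otimes k}$. This is the Hilbert space of bounded sequences, modulo null sequences, with inner product $\lim\langle\cdot,\cdot\rangle$. We denote its norm by $|\cdot|$ as well.

Let $x_1,\dots,x_k$ be independent standard Gaussian vectors in $\R^n$. For $V\subset[k]$, let $J_VZ$ be the tensor obtained from $Z$ by contracting leg $i$ with $x_i$ for every $i\in V$. It is a function of $x_V=(x_i)_{i\in V}$. The map $J_V$ is an isometry onto the space of tensor-valued functions that are linear in each $x_i$, $i\in V$.

For $d\notin V$, let $\nu_d$ denote $\nu$ applied to a tensor viewed as a matrix whose rows are indexed by leg $d$. Let $U_d$ denote the action of a matrix $U$ on that leg. The tensors whose leg $d$ is thin after contracting $V$ form the closed subspace
\[
\cS(d,V)=\{Z\in\cH:\ \lim\E\nu_d(J_VZ)=0\}.
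\]
Let $S(d,V)$ be the orthogonal projection onto it. Finally, call a matrix function $U=U(x_V)$ \emph{rare} if $0\preceq U\preceq\Id$ and $\lim\E\tr\tau U=0$.

\begin{lemma}\label{lem-rare}
Let $d\notin V$.
\begin{enumerate}[(i)]
\item If $Z\in\cS(d,V)$, there is a rare projection-valued $U(x_V)$ with $U_dJ_VZ\approx J_VZ$.
\item If $Z\perp\cS(d,V)$, then $U_dJ_VZ\approx0$ for every rare $U(x_V)$.
\item If $V\subseteq V'$ and $d\notin V'$, then $\cS(d,V)\subseteq\cS(d,V')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (i) and (iii) follow from parts (ii) and (iii) of Lemma \ref{lem-nu}. For (ii), let $F=U_dJ_VZ$. Lemma \ref{lem-nu}(i) and Cauchy--Schwarz give $\lim\E\nu_d(F)=0$. The orthogonal projection of $F$ onto the range of $J_V$ is obtained by applying $\Pi_1$ in each $x_i$, $i\in V$. By Lemma \ref{lem-hermite}, it equals $J_VZ'$ with $Z'\in\cS(d,V)$. Since $U^2\preceq U$,
\[
\lim\E|F|^2\leq\lim\E\langle F,J_VZ\rangle=\langle Z',Z\rangle=0. \qedhere
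\]
\end{proof}

\begin{lemma}\label{lem-commute}
If $V\subseteq V'$, $a\notin V$ and $d\notin V'$, then $S(a,V)$ and $S(d,V')$ commute.
\end{lemma}
\begin{proof}
For $a=d$ this follows from Lemma \ref{lem-rare}(iii). Let $a\neq d$. It suffices to show that the self-adjoint operator $S(a,V)$ preserves $\cS(d,V')$. Take $Z\in\cS(d,V')$ and put $Z'=S(a,V)Z$. Choose a rare projection $U(x_V)$ with $U_aJ_VZ'\approx J_VZ'$. Lemma \ref{lem-rare}(ii), applied to $Z-Z'$, gives
\[
J_VZ'\approx U_aJ_VZ .
\]
Now contract the legs in $V'\setminus V$. This is an isometry, so it preserves the relation $\approx$.

If $a\notin V'$, we get $J_{V'}Z'\approx U_aJ_{V'}Z$. In the matrix whose rows are indexed by leg $d$, the operator $U_a$ is a right multiplication by a contraction. Hence $Z'\in\cS(d,V')$ by Lemma \ref{lem-nu}(i).

If $a\in V'$, let $\tilde x$ be obtained from $x=x_{V'}$ by replacing $x_a$ with $(2U-\Id)x_a$. By linearity in $x_a$,
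\[
J_{V'}Z'(x)\approx\tfrac12\big(J_{V'}Z(x)+J_{V'}Z(\tilde x)\big).
\]
The matrix $2U-\Id$ is orthogonal and depends only on $x_V$, so $\tilde x$ has the same law as $x$. Again $Z'\in\cS(d,V')$.
\end{proof}

The next lemma says that one contraction cannot make two legs thin.

\begin{lemma}\label{lem-mono}
Let $a,d,d'$ be distinct elements outside $V$, and let $V'=V\cup\{a\}$. Then
\[
S(d,V')\,S(d',V')\,(1-S(d,V))\,(1-S(d',V))=0 .
\]
\end{lemma}
\begin{proof}
The four factors commute, so their product projects onto the intersection of their ranges. Let $Z$ lie in this intersection. Write $y=x_a$, and let $F_1,\dots,F_n$ be the slices of $F=J_VZ$ along leg $a$, so that $J_{V'}Z=\sum_jy_jF_j$. By Lemma \ref{lem-rare}(i), there are rare $U(x_V,y)$ and $U'(x_V,y)$, acting on legs $d$ and $d'$ respectively, such that
\begin{equation}\label{eq-fixed}
U\sum_jy_jF_j\approx\sum_jy_jF_j\approx U'\sum_jy_jF_j .
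\end{equation}
We omit the subscripts indicating the legs. Define symmetric matrices, depending on $x_V$, by
\[
\bar U=\E_yU,\qquad D_{ij}=\E_y[(y_iy_j-\delta_{ij})U],
\]
and define $\bar U'$ and $D'_{ij}$ in the same way from $U'$. Both $\bar U$ and $\bar U'$ are rare, so $\bar UF\approx0\approx\bar U'F$ by Lemma \ref{lem-rare}(ii). Taking the Hermite coefficients of degree one in $y$ in \eqref{eq-fixed}, we obtain
\[
\Big(\sum_jD_{ij}F_j\Big)_{i\leq n}\approx(F_i)_{i\leq n}\approx\Big(\sum_lD'_{il}F_l\Big)_{i\leq n}.
\]
The matrices $D_{ij}$ and $D'_{il}$ act on different legs, so they commute. Therefore
\begin{align*}
|Z|^2&=\lim\E\sum_{i,j,l}\langle D_{ij}F_j,D'_{il}F_l\rangle=\lim\E\sum_{i,j,l}\langle D'_{il}F_j,D_{ij}F_l\rangle\\
&\leq\lim\Big(\E\sum_j\sum_{i,l}|D'_{il}F_j|^2\Big)^{1/2}\Big(\E\sum_l\sum_{i,j}|D_{ij}F_l|^2\Big)^{1/2}.
\end{align*}
For a tensor $w$ not depending on $y$, Bessel's inequality in degree two gives
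\[
\sum_{i,j}|D_{ij}w|^2\leq2\E_y|Uw|^2\leq2\langle w,\bar Uw\rangle ,
\]
and likewise for $D'$. Hence $|Z|^2\leq2\lim(\E\langle F,\bar U'F\rangle)^{1/2}(\E\langle F,\bar UF\rangle)^{1/2}=0$.
\end{proof}

\begin{lemma}\label{lem-pair}
If $T\in\cH$ is orthogonal to $\cS(d,\emptyset)$ for every $d\in[k]$, then
\[
\sum_{(a,d):\,a\neq d}\big|\big(1-S(d,[k]\setminus\{a,d\})\big)T\big|^2\geq|T|^2 .
\]
\end{lemma}
\begin{proof}
Let $\Phi=\prod_d(1-S(d,\emptyset))$, so that $\Phi T=T$. For a sequence $\pi=(a_1,\dots,a_j)$ of distinct legs, with $1\leq j\leq k-1$, write $V_\pi=\{a_1,\dots,a_{j-1}\}$. We construct orthogonal projections $\Phi_\pi$ with three properties:
\begin{enumerate}[(1)]
\item $\Phi_\pi$ is a polynomial in projections $S(d,V)$ with $V\subseteq V_\pi$;
\item $\Phi_\pi\preceq1-S(d,V_\pi)$ for every $d\notin\{a_1,\dots,a_j\}$;
\item for each $j$, the $\Phi_\pi$ with $\pi$ of length $j$ sum to $\Phi$.
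\end{enumerate}
For $j=1$, put $\Phi_{(1)}=\Phi$ and $\Phi_{(a)}=0$ for $a\neq1$.

Suppose that $\Phi_\pi$ is given, with $j\leq k-2$, and let $V'=\{a_1,\dots,a_j\}$. By (1) and Lemma \ref{lem-commute}, the projections $S(d,V')$, $d\notin V'$, commute with $\Phi_\pi$ and with each other. By (2) and Lemma \ref{lem-mono}, the projections $\Phi_\pi S(d,V')$ are mutually orthogonal. Let $d_0$ be the smallest leg outside $V'$, and set
\[
\Phi_{(\pi,d)}=\Phi_\pi S(d,V')\quad(d\neq d_0),\qquad
\Phi_{(\pi,d_0)}=\Phi_\pi\prod_{d\notin V'\cup\{d_0\}}(1-S(d,V')).
\]
These projections sum to $\Phi_\pi$ and satisfy (1) and (2). This completes the construction.

Now take $j=k-1$. Projections whose sum is a projection are mutually orthogonal, so $\sum_\pi|\Phi_\pi T|^2=|T|^2$. Consider those $\pi$ which end with $a$ and omit $d$. By (2), their projections sum to a projection dominated by $1-S(d,[k]\setminus\{a,d\})$. Summing over $(a,d)$ proves the lemma.
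\end{proof}

\subsection{Proof of Theorem \ref{thm-hessian}}

Suppose that the theorem fails for some $\eta$. Then there are sequences $n,H,Z$ with $\|H\|=1$ and $\|Z\|\leq1$ such that
\begin{equation}\label{eq-contra}
\lim\E\nu(Z)=0,\qquad\lim\|H-Z\|^2\leq\lim Q(H)-\eta .
\end{equation}
Here $\nu$ is defined from $\tau=\E H^2$, which has trace one.

Fix $j\geq0$, and let $k=j+2$ and $V=\{3,\dots,k\}$. For a tensor $T$ of order $k$ which is symmetric in its last $j$ legs, define the Wick polynomial
\[
\mathcal I(T)(x)=(j!)^{-1/2}\,\E\,T(\cdot,\cdot,x+\mathrm ig,\dots,x+\mathrm ig).
\]
The map $\mathcal I$ is an isometry onto the matrix-valued functions of Hermite degree $j$. Write $\Pi_jH=\mathcal I(T)$ and $\Pi_jZ=\mathcal I(T')$. Since $\Pi_jH=\nabla^2\Pi_ku$, the tensor $T$ is symmetric in \emph{all} of its legs.

View $T$ as a matrix with rows indexed by any one leg. Orthogonality of the Hermite components gives $TT^T=\E(\Pi_jH)^2\preceq\tau$. So $T=\tau^{1/2}B$ with $|B|_\op\leq1$, and $|\langle T,T''\rangle|\leq\nu_d(T'')$ for every tensor $T''$ and every $d$. Thus Lemma \ref{lem-pair} applies to $T$. By symmetry, all $k(k-1)$ terms in that lemma are equal, and so
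\begin{equation}\label{eq-weight}
|(1-S(1,V))T|^2\geq\frac{|T|^2}{(j+1)(j+2)} .
\end{equation}

We claim that $T'\in\cS(1,V)$. Lemma \ref{lem-hermite} gives $\lim\E\nu(\mathcal I(T'))=0$, which is the claim if $j=0$. For $j\geq1$ we use the polarization identity, with independent uniform signs $\xi_i$:
\[
J_VT'(x_V)=\frac{j^{j/2}}{\sqrt{j!}}\,\E_\xi\Big[\xi_3\cdots\xi_k\,\mathcal I(T')\Big(\frac{\xi_3x_3+\dots+\xi_kx_k}{\sqrt j}\Big)\Big].
\]
For fixed signs the argument of $\mathcal I(T')$ is a standard Gaussian vector, and the claim follows.

Consequently $|T-T'|\geq|(1-S(1,V))T|$ in $\cH$. By \eqref{eq-weight},
\[
\lim\|\Pi_j(H-Z)\|^2\geq\frac{\lim\|\Pi_jH\|^2}{(j+1)(j+2)} .
\]
Sum this over $j<j_0$. The remaining terms of $Q(H)$ total at most $j_0^{-2}$, so $\lim\|H-Z\|^2\geq\lim Q(H)-j_0^{-2}$. For large $j_0$ this contradicts \eqref{eq-contra}. \qed

\section{Two small Hermite coefficients imply superconcentration}\label{sec-super}

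In this section we prove \eqref{eq-main}. We first show that a positive semidefinite matrix function, after strong smoothing, is almost constant when tested against functions dominated by a fixed matrix. Theorem \ref{thm-hessian} says that such tests detect a definite part of any Hessian. Together these facts limit the growth of the Hessian along a Brownian motion.

\subsection{An estimate for short times}

\begin{lemma}\label{lem-entropy}
Let $G$ be a positive semidefinite matrix function with $|\E G|\leq1\leq\|G\|<\infty$. Let $\Lambda$ be a positive semidefinite matrix with $|\Lambda|=1$. Then for $0\leq\rho\leq1$,
\[
\E\big|\Lambda^{1/2}(P_\rho G-\E G)\Lambda^{1/2}\big|_\trn\leq\rho\sqrt{1+4\log\|G\|} .
\]
\end{lemma}
\begin{proof}
For a positive semidefinite $F\in L^2(\gamma)$ with $\E\tr F=1$, define
\[
\Ent F=\E\tr(F\log F)-\tr(\E F\log\E F).
\]
We use three known facts, in which $\tau$ is any positive definite matrix of trace one:
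\begin{equation}\label{eq-three}
\E|F-\E F|_\trn\leq\sqrt{2\Ent F},\qquad
\Ent F\leq\log\E\tr\big((\tau^{-1/2}F)^2\big),\qquad
\Ent P_\rho F\leq\rho^2\Ent F .
\end{equation}
We recall why they hold. All terms are continuous in $L^2(\gamma)$, so it is enough to check each on a dense class.

Let $\mathsf D(\omega,\omega')=\tr\omega(\log\omega-\log\omega')$ be the relative entropy of two density matrices. It satisfies
\[
\tfrac12|\omega-\omega'|_\trn^2\leq\mathsf D(\omega,\omega')\leq\log\tr\big((\omega'^{-1/2}\omega)^2\big).
\]
The first bound is Pinsker's inequality \cite{OP}. The second is the monotonicity of the sandwiched R\'enyi divergence in its order \cite{MDSFT}. If $F$ takes finitely many values $F_i$ with probabilities $p_i$, take $\omega=\bigoplus_ip_iF_i$ and $\omega'=\bigoplus_ip_i\tau$. Then $\mathsf D(\omega,\omega')=\Ent F+\mathsf D(\E F,\tau)$. This gives the second inequality in \eqref{eq-three}, and the choice $\tau=\E F$ gives the first.

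The third is the Bakry--\'Emery argument in matrix form (cf.\ \cite{CHT}). Let $F$ be smooth, bounded with bounded derivatives, and uniformly positive definite. Put $F_t=P_{\e^{-t}}F$. Integration by parts gives $-\frac{d}{dt}\Ent F_t=\mathsf I(F_t)$, where
\[
\mathsf I(F)=\sum_i\E\Psi(F,\partial_iF),\qquad\Psi(X,Y)=\int_0^\infty\tr\big((Y(X+s\,\Id)^{-1})^2\big)\,ds .
\]
The function $\Psi$ is quadratic in $Y$ and jointly convex \cite{Lieb}. Since $\partial_iF_t=\e^{-t}P_{\e^{-t}}\partial_iF$, Jensen's inequality gives $\mathsf I(F_t)\leq\e^{-2t}\mathsf I(F)$. Integrating yields $2\Ent F\leq\mathsf I(F)$. Applying this to each $F_t$ yields $\Ent F_t\leq\e^{-2t}\Ent F$.

We turn to the lemma. By continuity we may assume that $\Lambda$ is invertible. Put $a=\langle\E G,\Lambda\rangle\in(0,1]$, and take $F=a^{-1}\Lambda^{1/2}G\Lambda^{1/2}$ and $\tau=\Lambda^2$. The matrix $\tau^{-1/2}F$ is similar to $G/a$, so $\Ent F\leq\log(\|G\|^2/a^2)$. By \eqref{eq-three}, the square of the quantity to be bounded is at most
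\[
2\rho^2a^2\log(\|G\|^2/a^2)\leq\rho^2(4\log\|G\|+1). \qedhere
\]
\end{proof}

\begin{lemma}\label{lem-step}
For every $\eta>0$ there is $\theta\in(0,1/8)$, independent of $n$, with the following property. If $G$ is a positive semidefinite Hessian, $0<\rho^2\leq\theta$ and $H=P_\rho G$, then
\[
Q(H)\leq|\E G|\,\|H\|+\eta\|H\|^2+\e^{-\theta/\rho^2}\|G\|^2 .
\]
\end{lemma}
\begin{proof}
By homogeneity we may assume that $\|H\|=1$, so that $|\E G|\leq1\leq\|G\|$. Since $Q(H)\leq1$, we may also assume that $\|G\|^2\leq\e^{\theta/\rho^2}$. Let $\Lambda=(\E H^2)^{1/2}$, so that $|\Lambda|=1$. Let $\delta$ be given by Theorem \ref{thm-hessian} for $\eta/2$, and put $\lambda=1/(2\delta)$.

Let $Y(x)$ be the point nearest to $H(x)$ in the compact convex set $\{\lambda\Lambda B:|B|_\op\leq1\}$, and let $Z=H-Y$. Then $Y$ maximizes $\langle Z,\cdot\rangle$ over this set, so $\langle Z,Y\rangle=\lambda|\Lambda Z|_\trn$. Therefore
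\[
1=\|Y\|^2+\|Z\|^2+2\lambda\,\E|\Lambda Z|_\trn .
\]
In particular $\|Y\|\leq1$, $\|Z\|\leq1$ and $\E|\Lambda Z|_\trn\leq\delta$. Theorem \ref{thm-hessian} gives
\begin{equation}\label{eq-Y-lower}
\|Y\|^2\geq Q(H)-\eta/2 .
\end{equation}

For an upper bound on $\|Y\|$, set $Y_1=(YY^T)^{1/2}$ and $Y_2=(Y^TY)^{1/2}$. Both have the same Hilbert--Schmidt norm as $Y$. Write the singular value decomposition of $Y$ and apply Cauchy--Schwarz for the positive semidefinite form $H$. This gives $\langle H,Y\rangle\leq\langle H,Y_1\rangle^{1/2}\langle H,Y_2\rangle^{1/2}$. Since $\langle Z,Y\rangle\geq0$,
\begin{equation}\label{eq-CS}
\|Y\|^4\leq(\E\langle H,Y\rangle)^2\leq\E\langle H,Y_1\rangle\,\E\langle H,Y_2\rangle\leq\|Y\|\,\E\langle H,Y_1\rangle .
\end{equation}
Now $YY^T\preceq\lambda^2\Lambda^2$, so $Y_1\preceq\lambda\Lambda$ by operator monotonicity of the square root. Thus $Y_1=\lambda\Lambda^{1/2}B\Lambda^{1/2}$ with $|B|_\op\leq1$. By Lemma \ref{lem-entropy},
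\[
\E\langle H,Y_1\rangle\leq\E\langle\E G,Y_1\rangle+\lambda\rho\sqrt{1+4\log\|G\|}\leq|\E G|\,\|Y\|+\lambda\sqrt{3\theta}.
\]
With \eqref{eq-CS} this gives $\|Y\|^4\leq|\E G|\,\|Y\|^2+\lambda\sqrt{3\theta}$, and hence $\|Y\|^2\leq|\E G|+(3\lambda^2\theta)^{1/4}$. Choose $\theta$ so that the last term is at most $\eta/2$, and use \eqref{eq-Y-lower}.
\end{proof}

\subsection{Proof of the inequalities (\ref{eq-main})}

Let $f$ be as in Theorem \ref{thm-convex}, normalized so that $\cE=1$. Put $W_k=\|\Pi_kf\|^2$. Then $\sum_kkW_k=1$, $W_1=|b(f)|^2$ and $2W_2=|A(f)|^2$.

Let $(B_t)$ be a standard Brownian motion in $\R^n$, and let $f_t(x)=\E f(x+\sqrt{1-t}\,g)$. For $t<1$ this function is smooth and convex. The Hermite expansion gives
\begin{align*}
D(t)&:=\E|\nabla f_t(B_t)|^2=\sum_{k\geq1}kt^{k-1}W_k=\E\langle\nabla f(g),\nabla f(g^t)\rangle,\\
\varphi(t)&:=\E|\nabla^2f_t(B_t)|^2=\sum_{k\geq2}k(k-1)t^{k-2}W_k=D'(t).
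\end{align*}
Moreover $\var f=\sum_{k\geq1}W_k=\int_0^1D(t)\,dt$. Since $\kappa=W_1+2W_2$, the lower bounds in \eqref{eq-main} and the inequality $\kappa\leq1$ are immediate. We also have $\varphi(1/2)\leq1$, because $(k-1)2^{2-k}\leq1$.

Put $\epsilon=\varphi(0)=|A(f)|^2$. The matrices $\nabla^2f_t(B_t)$ are positive semidefinite with mean $A(f)$. If $\epsilon=0$ they vanish, so $f$ is affine, $\kappa=1$, and \eqref{eq-main} holds. We may therefore assume that $\epsilon>0$. The following lemma takes the place of hypercontractivity.

\begin{lemma}\label{lem-growth}
For $0\leq t\leq1/8$ we have $\varphi(t)\leq C\epsilon^{1-Ct}$.
\end{lemma}
\begin{proof}
Let $\eta=10^{-5}$, and take $\theta$ from Lemma \ref{lem-step}. Define $h_0$ by $\e^{-\theta/(4h_0)}=\eta\epsilon$. Then $4h_0\leq\theta$ and $h_0\leq1/24$. Fix $0\leq s\leq1/4$ and $0<h\leq h_0$, and let $\rho^2=4h$.

Given $B_s$, the function $G(x)=\nabla^2f_{s+1/4}(B_s+x/2)$ is a positive semidefinite Hessian. For $0\leq r\leq1$ it satisfies
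\[
P_rG(x)=\nabla^2f_{s+r^2/4}(B_s+rx/2).
\]
Let $w_j$ be the average of $\|\Pi_jG\|^2$ over $B_s$. It follows that
\begin{equation}\label{eq-taylor}
\varphi(s+r^2/4)=\sum_{j\geq0}r^{2j}w_j\qquad(0\leq r\leq1).
\end{equation}
Apply Lemma \ref{lem-step} to $G$, average over $B_s$, and use Cauchy--Schwarz. Since $\varphi(s+1/4)\leq1$ and $\e^{-\theta/\rho^2}\leq\eta\epsilon\leq\eta\varphi(s+h)$, we get
\begin{equation}\label{eq-averaged}
\sum_{j\geq0}\frac{\rho^{2j}w_j}{(j+1)(j+2)}\leq\sqrt{\varphi(s)\varphi(s+h)}+2\eta\varphi(s+h).
\end{equation}

Write $\Delta(s,h)=\log_2(\varphi(s+h)/\varphi(s))$. By \eqref{eq-taylor}, the numbers $p_j=\rho^{2j}w_j/\varphi(s+h)$ sum to one, and $\sum_j2^jp_j=\varphi(s+2h)/\varphi(s+h)$. Jensen's inequality gives $\sum_jjp_j\leq\Delta(s+h,h)$. Applying it again, to the convex function $(j+2)^{-2}$, we deduce from \eqref{eq-averaged} that
\[
\big(2+\Delta(s+h,h)\big)^{-2}\leq2^{-\Delta(s,h)/2}+2\eta .
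\]
Since $2^{-20}+2\eta<82^{-2}$, we have shown that for $s\leq1/4$ and $h\leq h_0$,
\begin{equation}\label{eq-double}
\Delta(s,h)\geq40\quad\Longrightarrow\quad\Delta(s+h,h)\geq80 .
\end{equation}

Suppose that $\Delta(s_0,h_0)\geq40$ for some $s_0\leq1/8$. By \eqref{eq-double}, $\log_2\varphi$ increases by at least $40$ on one of the two halves of $[s_0+h_0,s_0+2h_0]$. Repeating this, we find points $s_i$ with $\Delta(s_i,2^{-i}h_0)\geq40$ and $s_{i+1}\leq s_i+\frac32\,2^{-i}h_0$. All of them satisfy $s_i\leq s_0+3h_0\leq1/4$, so the iteration never stops. This contradicts the uniform continuity of $\log\varphi$ on $[0,1/2]$.

Hence $\Delta(s,h_0)<40$ for all $s\leq1/8$. As $\varphi$ is non-decreasing, for $t\leq1/8$ we obtain
\[
\varphi(t)\leq2^{40(1+t/h_0)}\epsilon=2^{40}\,\epsilon\,(\eta\epsilon)^{-160t(\log2)/\theta}. \qedhere
\]
\end{proof}

We can now finish the proof. By Lemma \ref{lem-growth}, there is an absolute constant $t_0\in(0,1/8]$ with $\varphi(t_0)\leq C\epsilon^{1/2}$. Therefore
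\[
D(t_0)=W_1+\int_0^{t_0}\varphi(t)\,dt\leq C\kappa^{1/2}.
\]
The same bound holds for $t\leq t_0$, since $D$ is non-decreasing. For $t\geq t_0$, write $t=t_0^\alpha$, where $(1-t)/\log(1/t_0)\leq\alpha\leq1$. The power series of $D$ has non-negative coefficients, so H\"older's inequality gives
\begin{equation}\label{eq-holder}
D(t)\leq D(t_0)^\alpha D(1)^{1-\alpha}\leq C\kappa^{c(1-t)} .
\end{equation}
This is the first upper bound in \eqref{eq-main}. Integrating it over $t\in[0,1]$ gives $\var f\leq C/\log(\e/\kappa)$, which is the second. \qed

\section{A deviation bound based on two Hermite coefficients}\label{sec-dev}

We may take $c\leq1$ in \eqref{eq-main}. Both upper bounds there are then non-decreasing in $\cE\geq\kappa$. So if $f$ is $\sigma$-Lipschitz, $\cE$ may be replaced by $\sigma^2$.

\begin{proof}[End of the proof of Theorem \ref{thm-convex}]
It remains to prove the deviation bound. As in \cite[Section 3]{DEZ}, we control the quadratic variation of the Doob martingale $S_t=f_t(B_t)$.

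Rescale so that $\sigma=1$, and put $L=\log(\e/\kappa)$. For $r\leq1/\sqrt L$ the bound is trivial, and for $r\geq\sqrt L$ it follows from the Gaussian concentration inequality. Otherwise, let $h=r/\sqrt L$, so that $h\leq1\leq Lh$. Since $|\nabla f_t|\leq1$,
\[
[S]_1\leq h+\int_0^{1-h}|\nabla f_t(B_t)|^2\,dt .
\]
By \eqref{eq-main}, the integral has mean at most $C\int_0^{1-h}\e^{-cL(1-t)}dt\leq C\e^{-cLh}/L$. Markov's inequality gives $\P([S]_1>2h)\leq C\e^{-cLh}$. The exponential inequality for continuous martingales gives
\[
\P\big(|S_1-S_0|\geq r,\ [S]_1\leq2h\big)\leq2\e^{-r^2/(4h)} .
\]
As $Lh=r^2/h=r\sqrt L$, adding the two estimates completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-field}]
Write $X_i=\langle v_i,g\rangle$ and $X_i'=\langle v_i,g'\rangle$, and let $f(x)=\max_i\langle v_i,x\rangle$. This function is convex and $\sigma$-Lipschitz, and $\nabla f(g)=v_I$ almost surely. Integration by parts gives $b(f)=\E v_I$ and $A(f)=\E[gv_I^T]$. Since $A(f)$ is symmetric,
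\[
|b(f)|^2=\E R(I,I'),\qquad|A(f)|^2=\tr A(f)^2=\E\big[\langle v_I,g'\rangle\langle v_{I'},g\rangle\big]=\E[X'_IX_{I'}].
\]
Thus $\kappa(f)$ is the quantity \eqref{eq-kappa-field}. Also $\E\langle\nabla f(g),\nabla f(g^\rho)\rangle=\E R(I,I^\rho)$. The result now follows from Theorem \ref{thm-convex}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-sym}]
Let $f(x)=\sup_{v\in T}\langle v,x\rangle$ and $A=A(f)$. Then $A\succeq0$, and $\tr A=\E\langle\nabla f(g),g\rangle=m$ by homogeneity.

In case (i), the vector $b(f)$ is fixed by the group, so it vanishes. The eigenspaces of $A$ are invariant, so each has dimension at least $d$. Hence $|A|_\op\leq m/d$ and $\kappa\leq|A|_\op\tr A\leq m^2/d$.

In case (ii), $f$ is even, so again $b(f)=0$. For a matrix $B$ of trace zero, the function $s\mapsto\E f(\e^{sB}g)$ is minimal at $s=0$, where its derivative is $\langle A,B\rangle$. Hence $A=(m/n)\Id$ and $\kappa=m^2/n$.

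In both cases Theorem \ref{thm-convex} gives the conclusion.
\end{proof}

\section{Noise sensitivity of convex sets}\label{sec-sets}

To prove Theorem \ref{thm-sets}, we apply Theorem \ref{thm-convex} to the logarithm of a smoothed indicator. Let $p=\gamma(K)$, which we may assume to be positive. The quantity to be estimated is
\[
\Gamma(\rho)=\P(g\in K,\ g^\rho\in K)-p^2=\sum_{k\geq1}\rho^k\|\Pi_k\1_K\|^2 .
\]
The first two terms give the lower bound in the theorem, and they also show that $\kappa\leq2\Gamma(1)\leq1/2$. Define
\[
q=P_{1/2}\1_K,\qquad f=-\log q\geq0 .
\]
The function $f$ is smooth, and it is convex by Pr\'ekopa's theorem \cite{Pre}. Up to a constant factor, $q(x)\e^{|x|^2/6}$ equals $\int_K\e^{\frac23\langle x,z\rangle-\frac23|z|^2}dz$, which is log-convex in $x$. Thus
\begin{equation}\label{eq-smooth}
0\preceq\nabla^2f\preceq\tfrac13\Id .
\end{equation}

\begin{lemma}\label{lem-log}
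We have $\E|\nabla f|^2\leq Cp^{-C}$ and $\kappa(f)\leq Cp^{-C}\kappa^{1/4}$.
\end{lemma}
\begin{proof}
By \eqref{eq-smooth}, $0\leq f(x-3\nabla f(x))\leq f(x)-\frac32|\nabla f(x)|^2$. So $|\nabla f|^2\leq\frac23f$, and $\sqrt f$ is $6^{-1/2}$-Lipschitz. Gaussian concentration gives $\P(|\sqrt f-\E\sqrt f|\geq r)\leq2\e^{-3r^2}$. Since $\P(q\geq p/2)\geq p/2$, it follows that $\E\sqrt f\leq C\sqrt{\log(2/p)}$. Using $2f\leq\frac52(\sqrt f-\E\sqrt f)^2+10(\E\sqrt f)^2$, we obtain
\begin{equation}\label{eq-exp}
\E\e^{2f}\leq Cp^{-C}.
\end{equation}
In particular $\E|\nabla f|^2\leq\frac23\E f\leq Cp^{-C}$.

Write $b_K=b(\1_K)$ and $A_K=A(\1_K)$, and let $B=\E[q\nabla^2f]\succeq0$. We have $\E\nabla q=b_K/2$ and $\E\nabla^2q=A_K/4$. In terms of $f$, these identities read
\[
\E[q\nabla f]=-\tfrac12b_K,\qquad\E[q\nabla f\nabla f^T]-B=\tfrac14A_K .
\]
Since $f$ is convex, the probability measure $\mu=p^{-1}\e^{-f}\gamma$ satisfies the Poincar\'e inequality with constant one \cite{BL}. With \eqref{eq-smooth}, this gives $\cov_\mu(\nabla f)\preceq\E_\mu(\nabla^2f)^2\preceq B/(3p)$. Consequently
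\[
0\preceq\tfrac23B\preceq-\tfrac14A_K+\tfrac1{4p}b_Kb_K^T .
\]
The Hilbert--Schmidt norm is monotone on positive semidefinite matrices, so $|B|\leq C\sqrt\kappa/p$.

Let $\Lambda\succeq0$ satisfy $|\Lambda|=1$ and $\langle A(f),\Lambda\rangle=|A(f)|$. By Cauchy--Schwarz and the inequality $\e^f\nabla^2f\preceq\nabla^2\e^f$,
\[
|A(f)|^2\leq\E\big[q\langle\nabla^2f,\Lambda\rangle\big]\,\E\big[\e^f\langle\nabla^2f,\Lambda\rangle\big]\leq|B|\,|A(\e^f)|\leq\sqrt2\,|B|\,\|\e^f\| .
\]
The integration by parts used here is justified by \eqref{eq-smooth}. By \eqref{eq-exp}, $|A(f)|^2\leq Cp^{-C}\sqrt\kappa$.

Finally, let $v$ be a unit vector. The Poincar\'e inequality and \eqref{eq-smooth} give $\var(\partial_vf)\leq\E|\nabla^2f\,v|^2\leq|A(f)|$. Since $p\,\E\partial_vf=\E[q\,\partial_vf]-\cov(q,\partial_vf)$, we get $|b(f)|\leq(\sqrt\kappa+|A(f)|^{1/2})/p$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sets}]
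If $f$ is constant then $\Gamma\equiv0$. Otherwise, Theorem \ref{thm-convex} with $\rho=1/4$ and Lemma \ref{lem-log} give
\[
\var(P_{1/2}f)=\sum_{k\geq1}4^{-k}\|\Pi_kf\|^2\leq\E\langle\nabla f(g),\nabla f(g^{1/4})\rangle\leq Cp^{-C}\kappa^{c}.
\]
The function $\log t-t$ is increasing on $(0,1]$, so it is non-negatively correlated with $t$. Hence
\[
\Gamma(1/4)=\var q\leq\cov(q,\log q)=-\cov(\1_K,P_{1/2}f)\leq\var(P_{1/2}f)^{1/2}\leq Cp^{-C}\kappa^c .
\]
We also have $\Gamma(1/4)\leq p$. A suitable geometric mean of these two bounds does not involve $p$, so $\Gamma(1/4)\leq C\kappa^c$ with new constants. The power series of $\Gamma$ has non-negative coefficients and $\Gamma(1)\leq1$. The interpolation used in \eqref{eq-holder} now gives $\Gamma(\rho)\leq C\kappa^{c(1-\rho)}$ for all $\rho$.
\end{proof}

\end{document}
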